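\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Unique continuation for minimal submanifolds at non-cylindrical singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a stationary integral varifold cannot have contact of infinite order with a multiplicity one tangent cone unless the two agree near the vertex, provided the cone has local barriers along its singular set. The codimension is arbitrary and the singular set need not be a linear subspace or a manifold. The proof constructs a monotone Almgren-type frequency function.
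\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Two smooth minimal submanifolds with contact of infinite order at a point agree near that point, because both are analytic. At a singular point analyticity gives no such information. The simplest form of the question there is the following: if a minimal submanifold approaches its tangent cone faster than every power of the radius, must it be the cone?

When the cone has multiplicity one and is smooth away from its vertex, the submanifold is a graph over it \cite{S2}, and the frequency method of Almgren \cite{Alm} and Garofalo--Lin \cite{GL} applies. Brena--Decio \cite{BD} treated contact between an area-minimizing current and a smooth minimal surface. For cones with non-isolated singularities, the best result we know is due to Sz\'ekelyhidi \cite{Sz}. He gave a positive answer for the hypercones $\bC_0\times\R$, where $\bC_0$ has smooth link and is strictly stable and strictly minimizing in the sense of Hardt--Simon \cite{HS}. He notes that the singular line prevents him from defining a frequency function. He uses instead a three annulus lemma based on the spectrum of the link, and barriers built slice by slice. The question is delicate: for smooth non-Euclidean metrics, the examples of Simon \cite{S4} approach such a cylinder to infinite order.

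Our aim is to remove the cylindrical structure and the restriction to codimension one.

The method is easiest to see for a Jacobi field $|x|v$ on an $m$-dimensional cone with smooth link. With $t=\log|x|$, the equation is
$$v''+mv'+Lv=0$$
for a symmetric operator $L$ on the link. If $F(t)=\int_{-\infty}^t\|v\|^2$ is finite, then the frequency $F'/2F$ is nondecreasing. Hence $F$ decays at most exponentially.

Two things go wrong when the link is singular. First, the submanifold is not a graph near the singular set, so $v$ has to be cut off. We control the discarded part by a non-concentration estimate in the spirit of Simon \cite{S3}, which follows here from the mean value inequality. Second, the cutoff error gets paired with $v'$, and this loses a full power of the cutoff scale. We recover it by averaging $v$ over a short range of dilations, which commutes with $L$. No spectral theory on the singular link is needed.

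Throughout, $m\ge2$, and $\bC\subset\R^n$ is a closed cone whose multiplicity one $m$-varifold $|\bC|$ is stationary, integral and has support $\bC$. Let $S=\operatorname{sing}\bC\cup\{0\}$ and $d=\operatorname{dist}(\cdot,\bC)$. Let $\rho$ be the regularity scale of $\bC$, defined in Section 2; in all our examples it is locally comparable to the distance to $S$. For an $m$-plane $P$, we write $\nabla_P$ and $\tr_P$ for the gradient and the trace along $P$.

\begin{defi}\label{strict}
The cone $\bC$ is \emph{strict} if each $z\in S\setminus\{0\}$ is the center of a ball $B$ on which there are a constant $\Lambda\ge1$ and a function $w$, positive and $C^2$ on $B\setminus\bC$, such that:
\begin{enumerate}
\item[(B1)] $0\le w\le\Lambda d$ in $B$;
\item[(B2)] $\tr_PD^2\log w+\Lambda|\nabla_P\log w|^2\ge\Lambda^{-1}\rho^{-2}$ in $B\setminus\bC$, for all $m$-planes $P$;
\item[(B3)] $\int_B\psi^2\rho^{m-n-2}dx<\infty$, where $\psi(x)$ is the supremum of $d/w$ over $(B\setminus\bC)\cap B_{\rho(x)/2}(x)$.
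\end{enumerate}
\end{defi}

Thus $\bC$ is locally the zero set of a strictly $m$-plurisubharmonic function, in the terminology of \cite{HL}, and (B3) is a finite energy condition. The definition involves only the cone. Nothing is required at the vertex, so $\bC$ need not be minimizing or stable.

In the next four statements, $\bC$ is strict, and $V$ is a stationary integral $m$-varifold in $B_1$ having $|\bC|$ as a tangent cone at $0$. The main result is

\begin{thm}\label{main}
If $\int_{B_r}d^2\,d\|V\|=O(r^k)$ as $r\to0$ for every $k$, then $V=|\bC|$ near the origin.
\end{thm}

It rests on a monotonicity property of the height function
$$H(t):=\int_{B_{e^t}}\frac{d^2}{|x|^{m+2}}\,d\|V\|.$$

\begin{thm}\label{mono}
Suppose that $0<H(t)<\infty$ for all $t\le-1$. There are $\theta=\theta(\bC)>0$ and $C<\infty$ with the following property. For every sufficiently negative $T$ there is a positive $C^2$ function $G$ on $[T-3,\,T-H(T)^\theta]$ such that
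$$|G-H|\le CH(T)^{1+\theta}$$
and the frequency $G'/2G$ is nondecreasing.
\end{thm}

This gives a precise order of contact.

\begin{thm}\label{order}
Suppose that $H(-1)<\infty$, and that $V$ does not agree with $|\bC|$ in any neighborhood of $0$. Then there is $\lambda\in[0,\infty)$ such that
$$\lim_{t\to-\infty}\frac{H(t+s)}{H(t)}=e^{2\lambda s}\qquad\text{for all }s\in\R.$$
If $\lambda>0$, then every sequence $t_j\to-\infty$ has a subsequence along which the graph functions of $e^{-t_j}V$ over $\bC$, divided by $H(t_j)^{1/2}$, converge smoothly on compact subsets of $\bC\setminus S$ to a nonzero Jacobi field, homogeneous of degree $1+\lambda$.
\end{thm}

\begin{cor}\label{density}
Let $\Theta(r)=r^{-m}\|V\|(B_r)$. If $\Theta(r)-\Theta(0^+)=O(r^k)$ for every $k$, then $V=|\bC|$ near the origin.
\end{cor}

The last theorem supplies cones to which these results apply.

\begin{thm}\label{examples}
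The following cones are strict.
\begin{enumerate}
\item[(a)] Minimal hypercones whose singular points, apart from the vertex, are edge points (Definition \ref{edge}) modelled on strictly stable, strictly minimizing cones with smooth link.
\item[(b)] The cubic hypercones $\{(x,\zeta)\in\R^N\times\R^j:\sum_i\zeta_i\langle A_ix,x\rangle=0\}$, where $j\ge4$, $N\ge8$, and the $A_i$ are symmetric matrices with $A_iA_k+A_kA_i=2\delta_{ik}I$.
\item[(c)] The cones of real $p\times q$ matrices of rank less than $p$, for $p\ge2$ and $q\ge p+3$.
\end{enumerate}
\end{thm}

Class (a) contains $\bC_0\times\R^l$ for every $l$, so Theorem \ref{main} includes the theorem of \cite{Sz}. The singular sets in (b) are in general curved. The cones in (c) have codimension at least four, and $p-1$ nested singular strata.

\begin{rem}
We do not settle the question for completely arbitrary cones. Higher multiplicity is not covered, nor are edges modelled on cones that fail to be strictly stable or strictly minimizing.
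\end{rem}

Section 2 proves the non-concentration estimate and writes $V$ as a graph. Section 3 constructs the frequency function. Section 4 derives doubling, unique continuation and the blow-up. Section 5 proves Theorem \ref{examples}.

\section{Preliminaries and non-concentration}

We use the monotonicity formula, the constancy theorem, and Allard's compactness and regularity theorems, as in \cite{Al,S1}. In particular $\mathcal H^m(S)=0$. There is $M$ such that $\|V\|(B_s(x))\le Ms^m$ whenever $B_s(x)\subset B_{1/2}$. Constants $C,c$ depend only on $\bC$ and $M$.

For $y\in\bC\setminus S$, let $r(y)$ be the supremum of the $r\le|y|$ such that $\bC$ agrees in $B_r(y)$ with a graph, over the $r$-disc in $T_y\bC$, of a function with second derivatives bounded by $1/r$. Put $r=0$ on $S$, and
$$\rho(x):=\inf_{y\in\bC}\big(|x-y|+r(y)\big).$$
Then $\rho$ is $1$-Lipschitz, homogeneous of degree one and positive off $S$. Also $d\le\rho\le\operatorname{dist}(\cdot,S)$. A Whitney partition of unity gives a smooth $\tilde\rho$ on $\R^n\setminus S$, comparable to $\rho$, with $|D^j\tilde\rho|\le C_j\rho^{1-j}$. We write
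$$\hat d=d/|x|,\qquad\hat\rho=\rho/|x|,\qquad\mu=|x|^{-m}\|V\|.$$
Thus $H(t)=\int_{B_{e^t}}\hat d^2d\mu$. Integrands containing a factor $d$ are taken to vanish on $\bC$.

\begin{lem}\label{NC}
There is $\alpha=\alpha(\bC)\in(0,1)$ such that, for $T\le-3$ and $0<h\le1$,
$$\int_{B_{e^{T-h}}}\hat d^2\hat\rho^{-2-2\alpha}\,d\mu\le Ch^{-2m}H(T).$$
\end{lem}

\begin{proof}
Let $B,w,\Lambda$ be as in Definition \ref{strict}, with $z\in\partial B_1$. We work with a rescaling of $V$ defined near $B$.

For $a\in\{0,\alpha\}$ let $\phi=\log w-a\log\tilde\rho$. By (B2), if $\alpha$ is small,
$$\tr_PD^2\phi+2\Lambda|\nabla_P\phi|^2\ge\big(\Lambda^{-1}-C\alpha-C\Lambda\alpha^2\big)\rho^{-2}\ge0.$$
So $\Phi=e^{2\Lambda\phi}$ satisfies $\tr_PD^2\Phi\ge0$ off $\bC$. By (B1) and $d\le\rho$, it extends continuously by zero to $\bC$.

If $g$ is smooth, convex, nondecreasing and zero near $0$, then $g(\Phi)\in C^2(B)$ and $\tr_PD^2g(\Phi)\ge0$ for all $P$. The mean value inequality on stationary varifolds \cite{MS,S1} applies to $g(\Phi)$. Letting $g$ tend to the identity gives
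$$\Phi(x)\le Cs^{-m}\int_{B_s(x)}\Phi\,d\|V\|\qquad\text{for }x\in\spt V,\ B_s(x)\subset B.$$
By the usual absorption argument, the same holds for $\Phi^{1/\Lambda}$. Using (B1), we get
\begin{equation}\label{sup}
(w^2\rho^{-2a})(x)\le Cs^{-m}\int_{B_s(x)}d^2\rho^{-2a}\,d\|V\|.
\end{equation}

For $y\in\frac12B\setminus\bC$, the ball $B_{\rho(y)/4}(y)$ lies in $B$, and $\psi\ge(d/w)(y)$ on it. Averaging over this ball, and using Fubini's theorem, the mass bound and (B3), we find
\begin{equation}\label{fub}
\int_{\frac12B\setminus\bC}\frac{d^2}{w^2\rho^2}\,d\|V\|\le C\int_B\psi^2\rho^{-n-2}\,\|V\|\big(B_{\rho(x)/3}(x)\big)\,dx\le C.
\end{equation}

Let $K\subset\frac14B$, and let $K_s$ be its $s$-neighborhood, with $s$ small. Multiply \eqref{sup} and \eqref{fub}, first with $a=\alpha$ and then with $a=0$. Since $\rho^{-2\alpha}\le C\rho^{-2}$,
$$\int_Kd^2\rho^{-2-2\alpha}d\|V\|\le Cs^{-m}\int_{K_s}d^2\rho^{-2}d\|V\|\le Cs^{-2m}\int_{K_{2s}}d^2\,d\|V\|.$$

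Finitely many of the balls $\frac14B$ cover the part of $S$ in a thin annulus about $\partial B_1$. On the rest of that annulus $\rho\ge c$. Take $s=ch$, and sum over dilates of the annulus which cover $B_{e^{T-h}}\setminus\{0\}$ with bounded overlap.
\end{proof}

For the rest of this section and the next, $0<H<\infty$. Fix a very negative $T$, and rescale $V$ so that $T=0$. Set
\begin{equation}\label{param}
\eps=H(0),\quad\delta=\eps^{1/(4m+8)},\quad h=\delta^{\alpha/(2m+1)}=:\eps^\theta,\quad E^2=h^{-2m}\eps.
\end{equation}
Then $\eps$ is as small as we wish, $\delta\ll h$, and
$$\delta^\alpha E^2=\eps^{1+\theta}.$$

Let $\Sigma=(\bC\setminus S)\cap\partial B_1$. We identify $\bC\setminus S$ with $\R\times\Sigma$ through $y=e^t\omega$, so that $|y|^{-m}d\mathcal H^m=dt\,d\omega$. A prime denotes $\partial_t$, and $\nabla$ is the full derivative on $\R\times\Sigma$. Norms $\|\cdot\|$ and inner products without subscript are those of $L^2(\Sigma)$. For a normal field $v$,
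$$|y|v\ \text{ is a Jacobi field}\iff v''+mv'+Lv=0.$$
Here $L$ is the normal Laplacian of $\Sigma$ plus a symmetric term of order zero. Put
$$\Omega=\{t\le-h,\ \hat\rho\ge\delta\}\subset\R\times\Sigma,\qquad\Gamma=\Omega\cap\{\hat\rho\le2\delta\}.$$
Mollifying an indicator function gives $\chi\in C_c^\infty(\Sigma)$ with $0\le\chi\le1$ and $|\nabla^j\chi|\le C\delta^{-j}$ for $j\le2$, equal to $1$ on $\{\hat\rho\ge2\delta\}$ and supported in $\{\hat\rho>\delta\}$.

\begin{lem}\label{graph}
Over $\Omega$, the varifold $V$ is the multiplicity one graph of a smooth normal field $|y|v$. The field $q:=v''+mv'+Lv$ satisfies $\|q\|_{L^2(\Omega)}\le C\delta E$, and
\begin{gather}
\|v\|_{L^2(\Omega)}+\|\nabla v\|_{L^2(\Omega)}\le CE,\label{e1}\\
\delta^{-1}\|v\|_{L^2(\Gamma)}+\|\nabla v\|_{L^2(\Gamma)}\le C\delta^\alpha E,\label{e2}\\
\Big|H(t)-\int_{-\infty}^t\|\chi v\|^2\Big|\le C\delta E^2\qquad\text{for }t\le-h.\label{e3}
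\end{gather}
\end{lem}

\begin{proof}
Let $x\in\spt V\cap B_{e^{-h/4}}$, $x\neq0$. The lower density bound in the ball of radius $\frac1{10}|x|\min(\hat d(x),h)$ about $x$ gives
$$\hat d(x)^2\min(\hat d(x),h)^m\le C\eps.$$
As $h^{m+2}\gg\eps$, it follows that $\hat d(x)\le C\delta^4$.

Let $y\in\Omega^+:=\{t<-h/2,\ \hat\rho>\delta/2\}$, and rescale $B_{c\delta|y|}(y)$ to unit size. If $c$ and then $\delta$ are small, both $\bC$ and $\spt V$ are as close as we wish to a plane there. By compactness and constancy, $V$ is then close to $Q(y)$ times that plane, for an integer $Q(y)\ge0$.

A smoothly weighted mass ratio varies continuously along the ray $\{sy:0<s\le1\}$, so $Q$ is constant on this ray. It equals $1$ at the scales along which $V$ converges to $|\bC|$. Hence $Q=1$. Allard's theorem now makes $V$ a graph over $\Omega^+$, with
$$|\nabla^jv|\le C\delta^{4-j}\qquad(j\le3).$$
This graph contains all points of $\spt V\cap B_{e^{-h}}$ with $\hat\rho\ge\delta$.

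Both $v$ and $0$ solve the minimal surface system over $\bC$. So $v$ solves a homogeneous linear elliptic system, with controlled coefficients on the scale $s=c\min(\hat\rho(y),h)$. For $y\in\Omega$, interior estimates on the $s$-ball $D_s(y)\subset\Omega^+$ of $\R\times\Sigma$ give
\begin{equation}\label{int}
\sum_{j\le2}s^{2j}|\nabla^jv(y)|^2\le Cs^{-m}\int_{D_s(y)}|v|^2.
\end{equation}
On the graph, $d=|y||v|$. Integrating \eqref{int} and using Lemma \ref{NC}, with $h/4$ in place of $h$, gives \eqref{e1} and \eqref{e2}.

The remainder $q$ is quadratic:
$$|q|\le C\delta^{-1}J^2,\qquad J:=\delta^{-1}|v|+|\nabla v|+\delta|\nabla^2v|.$$
We have $J\le C\delta^3$, and $\|J\|_{L^2(\Omega)}\le C\delta^{-1}\eps^{1/2}$ by \eqref{int}. This proves the bound on $q$.

It remains to prove \eqref{e3}. By Lemma \ref{NC}, the region $\{\hat\rho\le3\delta\}$ contributes at most $C\delta^2E^2$ to either term. On the graph, $\hat d^2d\mu=(1+O(\delta))|v|^2dt\,d\omega$, and the graph point $x$ over $y$ satisfies $|y|\le|x|\le e^\delta|y|$. The remaining discrepancy is therefore at most
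$$C\delta E^2+\int_{t-\delta}^t\|\chi v\|^2.$$
Finally, $\|\chi v(t)\|^2=2\int_{-\infty}^t\langle\chi v,\chi v'\rangle\le CE^2$ by \eqref{e1}.
\end{proof}

\section{The frequency function}

We begin with the frequency identity, in the Hilbert space form familiar from Agmon--Nirenberg \cite{AN}.

\begin{lem}\label{freq}
Let $U$ be a smooth normal field on $(-\infty,b]\times\Sigma$, supported in $(-\infty,b]\times K$ with $K$ compact. Put $f=U''+mU'+LU$, and suppose that $U,\nabla U,f\in L^2$. Define
$$F(t)=\int_{-\infty}^t\|U\|^2,\qquad\eta=\int_{-\infty}^b\int_\Sigma|f|\,(|U|+|U'|).$$
Then, for all $\lambda\in\R$ and $t\le b$,
\begin{equation}\label{id}
\Big|F''-4\lambda F'+4\lambda^2F-4\int_{-\infty}^t\|U'-\lambda U\|^2\Big|\le2\eta.
\end{equation}
\end{lem}

\begin{proof}
Let $D(t)=\int_{-\infty}^t\|U'\|^2$ and $\mathcal E=\|U'\|^2+\langle LU,U\rangle$. The function $\mathcal E$ is integrable. By the symmetry of $L$,
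$$\mathcal E'=-2m\|U'\|^2+2\langle f,U'\rangle.$$
Hence $\mathcal E=-2mD+2\int_{-\infty}^t\langle f,U'\rangle$.

For $Z=\langle U,U'\rangle-2D$, the equation gives
$$Z'=-\mathcal E-m\langle U,U'\rangle+\langle f,U\rangle=-mZ+\langle f,U\rangle-2\int_{-\infty}^t\langle f,U'\rangle.$$
Since $Z\to0$ along a sequence $t\to-\infty$, and $m\ge2$, integration yields $|Z|\le\eta$.

Now $F'=2\int_{-\infty}^t\langle U,U'\rangle$ and $F''=4D+2Z$. So the expression inside the absolute value in \eqref{id} is $2Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mono}]
We keep the notation \eqref{param}, and let $\tau=\delta^\alpha$. Choose a smooth $\varphi\ge0$, supported in $[0,1]$, with integral one. Set
$$\bar v(t)=\int_0^1\varphi(s)\,v(t-\tau s)\,ds,\qquad U=\chi\bar v\qquad(t\le-h).$$
This makes sense because the normal space of $\bC$ is constant along rays. Define $\bar q$ in the same way. Since $L$ does not depend on $t$,
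$$f=U''+mU'+LU=\chi\bar q+f_1,\qquad f_1=2\nabla_{\nabla\chi}\bar v+(\Delta\chi)\bar v.$$

By Lemma \ref{graph}, the term $\chi\bar q$ contributes at most $C\delta E^2$ to $\eta$. The term $f_1$ is supported in $\Gamma$, and \eqref{e2} gives
$$\|f_1\|_{L^2}\le C\delta^{\alpha-1}E.$$
To estimate $U'$ on $\Gamma$, we put the derivative on $\varphi$. By \eqref{e2} again,
$$\|U\|_{L^2(\Gamma)}+\|U'\|_{L^2(\Gamma)}\le C\tau^{-1}\|v\|_{L^2(\Gamma)}\le C\delta E.$$
Therefore
\begin{equation}\label{eta}
\eta\le C\delta^\alpha E^2=C\eps^{1+\theta}=:\eta_0.
\end{equation}

The averaging changes the height very little. By \eqref{e1}, $\|U-\chi v\|_{L^2}\le\tau\|v'\|_{L^2(\Omega)}\le C\delta^\alpha E$. Together with \eqref{e3}, this gives
\begin{equation}\label{FH}
|F(t)-H(t)|\le C\eps^{1+\theta}\qquad(t\le-h).
\end{equation}

Put $G=F+2\eta_0e^{t^2/2}$. By \eqref{id}, for every $\lambda$,
$$G''-4\lambda G'+4\lambda^2G\ge-2\eta_0+2\eta_0\big(1+(t-2\lambda)^2\big)e^{t^2/2}\ge0.$$
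Taking $\lambda=G'/2G$ shows that $(\log G)''\ge0$. By \eqref{FH}, $|G-H|\le C\eps^{1+\theta}$ on $[-3,-h]$.
\end{proof}

We now return to the original scale. Since $H$ is nondecreasing, the log-convexity of $G$ has the following consequence.

\begin{cor}\label{three}
If $T$ is sufficiently negative and $H(T)^\theta\le\ell\le1$, then
$$H(T-2\ell)^2\le H(T-\ell)\,H(T-3\ell)+CH(T)^{2+\theta}.$$
\end{cor}

\section{The blow-up}

Suppose first that $H(t)=0$ for some $t$. Then $\spt V\subset\bC$ near $0$. By the constancy theorem, the multiplicity is constant on each component of $\bC\setminus S$ there. It equals one because $|\bC|$ is a tangent cone. As $\mathcal H^m(S)=0$, we get $V=|\bC|$ near $0$. So in Theorem \ref{order} we have $0<H<\infty$.

\begin{proof}[Proof of Theorem \ref{order}]
\emph{Step 1: a recursion.} Take $T,\ell$ as in Corollary \ref{three}, and put
$$a_i=H(T-i\ell),\qquad q_i=a_{i+1}/a_i\le1.$$
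The corollary applies at every $T-i\ell$. Dividing it by $a_{i+1}a_{i+2}$ gives
$$q_{i+2}\ge q_{i+1}-\frac{Ca_i^\theta}{q_i^2q_{i+1}}.$$

Let $0<b<1$, $c>0$ and $1\le k<j$. Suppose that $q_k\ge b$, that $q_i<b$ for $k<i<j$, and that $q_i\ge c$ for $k-1\le i<j$. Then $a_i\le b^{i-k-1}a_{k-1}$ for $k-1\le i\le j$. Summing the recursion gives
\begin{equation}\label{rec}
q_j\ge b-C_{b,c}\,a_{k-1}^\theta,
\end{equation}
where $C_{b,c}$ does not depend on $T,\ell,k,j$.

\emph{Step 2: doubling.} As in \cite{Sz}, we let the step size depend on the height. We claim that there are arbitrarily negative $T$ with
\begin{equation}\label{start}
H(T-2\ell)\ge\tfrac34H(T),\qquad\ell=H(T)^\theta.
\end{equation}
If not, start from a very negative $T_0$ and set $T_{i+1}=T_i-2H(T_i)^\theta$. Then $H(T_i)\le(\frac34)^iH(T_0)$. So the $T_i$ decrease to a finite limit at which $H$ vanishes, a contradiction.

Fix $T$ as in \eqref{start}, so negative that $C_{3/4,1/2}H(T)^\theta<\frac14$. Then $q_0,q_1\ge\frac34$. Suppose that $j$ is the first index with $q_j<\frac12$, and let $k<j$ be the last index with $q_k\ge\frac34$. Then \eqref{rec} gives $q_j>\frac12$, which is absurd. Hence $q_i\ge\frac12$ for all $i$. By the monotonicity of $H$, it follows that $H(t-1)\ge c_0H(t)$ for all $t\le T$, with some $c_0>0$.

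\emph{Step 3: the order.} Now fix any $\ell\in(0,1]$, and a very negative $T$. By Step 2, the $q_i$ are bounded below by a positive constant.

Let $0<b<\limsup q_i$. If $j$ is large and $q_j<b$, apply \eqref{rec} with the last $k<j$ such that $q_k\ge b$. This $k$ tends to infinity with $j$, so $\liminf q_j\ge b$. Thus $q_i$ converges to a positive limit.

Consequently $t^{-1}\log H(t)$ has a limit $2\lambda\in[0,\infty)$ as $t\to-\infty$, and $q_i\to e^{-2\lambda\ell}$. Since $\ell$ can be arbitrarily small and $H$ is monotone, we obtain $H(t+s)/H(t)\to e^{2\lambda s}$ for every $s$.

\emph{Step 4: the limit.} Suppose that $\lambda>0$, and let
$$v_j(t,\omega)=H(t_j)^{-1/2}\,v(t_j+t,\omega).$$
By Step 3 and interior estimates, $v_j$ is bounded in every $C^k$ on compact subsets of $\R\times\Sigma$. A subsequence converges to a solution of $v_\infty''+mv_\infty'+Lv_\infty=0$.

No mass is lost in the limit. By Lemma \ref{NC} with $h=1$, the region $\{\hat\rho<\sigma\}$ contributes at most $C_t\sigma^2$ to $H(t_j+t)/H(t_j)$. The contribution of the ball $B_{e^{t_j-R}}$ tends to $e^{-2\lambda R}$, which is small for large $R$. Hence
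$$\int_{-\infty}^t\|v_\infty\|^2=e^{2\lambda t},$$
and in particular $v_\infty\ne0$.

To prove homogeneity, fix $R$ and carry out the construction of Section 3 with $T=t_j+R+1$. Let $U_j$ and $F_j$ be the resulting functions, translated and normalized like $v_j$. By \eqref{FH}, $F_j\to e^{2\lambda t}$ locally uniformly on $t<R$. So $F_j''-4\lambda F_j'+4\lambda^2F_j\to0$ in distributions.

By \eqref{id} and \eqref{eta}, the nonnegative nondecreasing functions $\int_{-\infty}^t\|U_j'-\lambda U_j\|^2$ also tend to zero in distributions, and hence pointwise. Since $U_j\to v_\infty$ locally uniformly, $v_\infty'=\lambda v_\infty$. Thus $|y|v_\infty$ is homogeneous of degree $1+\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Summing over dyadic annuli gives $H(t)=O(e^{kt})$ as $t\to-\infty$, for every $k$. This is incompatible with the existence of a finite $\lambda$ in Theorem \ref{order}.
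\end{proof}

\begin{proof}[Proof of Corollary \ref{density}]
Let $\beta=|x^\perp|/|x|$, where $x^\perp$ is the component of $x$ normal to $V$. The monotonicity formula says that $\int_{B_r}\beta^2d\mu=\Theta(r)-\Theta(0^+)$. Dyadic annuli have bounded $\mu$-measure, so the Cauchy--Schwarz inequality gives $\int_{B_r}\beta\,d\mu=O(r^k)$ for every $k$.

Let $g$ be smooth and homogeneous of degree zero. Testing stationarity with $g\,\xi(\log|x|)\,x/|x|^m$ gives
$$\int g\,\xi'(1-\beta^2)\,d\mu=\int\xi\,\big(x^\perp\cdot\nabla g-m\beta^2g\big)\,d\mu.$$
Let $g$ approximate $\hat d^2$, with $g$ and $|x||\nabla g|$ uniformly bounded. Let $\xi$ rise linearly from $0$ to $1$ on $[s,s+1]$, and fall linearly to $0$ on $[T,T+1]$. We obtain
$$\int_{\{T<\log|x|<T+1\}}\hat d^2d\mu\le\int_{\{s<\log|x|<s+1\}}\hat d^2d\mu+C\int_{B_{e^{T+1}}}\beta\,d\mu.$$
The first term on the right tends to zero along the scales at which $V$ converges to $|\bC|$. So the hypothesis of Theorem \ref{main} holds.
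\end{proof}

\section{The case of edges and of determinantal cones}

For hypersurfaces, the barriers come from subcalibrations, as in Bombieri--De Giorgi--Giusti \cite{BDG}. Write $\mathcal M[f]=\operatorname{div}(\nabla f/|\nabla f|)$.

\begin{lem}\label{sub}
Let $n=m+1$. Suppose that on $B\setminus\bC$ we have $w>0$, that $w$ is comparable to $d|\nabla w|$, and that
$$|D^2w|\le C|\nabla w|/\rho,\qquad\mathcal M[w]\ge c\,d/\rho^2.$$
Then \textup{(B2)} holds for large $\Lambda$.
\end{lem}

\begin{proof}
Let $P=\nu^\perp$ and $e=\nabla w/|\nabla w|$. Then
$$\tr_PD^2w=|\nabla w|\mathcal M[w]+D^2w(e,e)-D^2w(\nu,\nu)\ge c\,w/\rho^2-C|\nabla_Pw|/\rho.$$
With $X=|\nabla_P\log w|$, the left side of (B2) is at least $c\rho^{-2}-CX/\rho+(\Lambda-1)X^2$.
\end{proof}

Let $\bC_0\subset\R^{k+1}$ be a non-flat minimal hypercone with smooth link, strictly stable and strictly minimizing. Let $d_0$ be the distance to it. Let $\mu_1<0$ be the first eigenvalue of $-\Delta-|A|^2$ on the link, with eigenfunction $\varphi_1>0$. Strict stability means that
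$$\gamma:=\tfrac{k-2}2-\sqrt{\big(\tfrac{k-2}2\big)^2+\mu_1}\in\big(0,\tfrac{k-2}2\big).$$

We use the following facts from \cite[Theorems 2.1 and 3.2]{HS}. Each of the two components of $\R^{k+1}\setminus\bC_0$ is foliated by the dilates of a smooth minimal hypersurface which meets each ray in that component once, transversally. Outside a ball, this leaf is a graph over $\bC_0$ with height comparable to $|x|^{-\gamma}$.

The next lemma joins the leaf to a faster decaying graph. Related constructions appear in \cite{FTW,Ni,Sz}.

\begin{lem}\label{model}
Let $\gamma<b<\frac{k-2}2$. There is $f_0\in C^\infty(\R^{k+1}\setminus\{0\})$, homogeneous of degree $1+b$, with $\nabla f_0\neq0$ and zero set $\bC_0\setminus\{0\}$, such that
$$\operatorname{sgn}(f_0)\,\mathcal M[f_0]\ge c\,d_0/|x|^2.$$
\end{lem}

\begin{proof}
Near $\bC_0$, let $f_2$ be the signed distance multiplied by $|x|^b/\varphi_1$. Here $\varphi_1$ is extended to be homogeneous of degree zero and constant along normal segments. The level sets of $f_2$ are, to first order, graphs of multiples of $|x|^{-b}\varphi_1$. On $\bC_0$,
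$$(\Delta+|A|^2)(|x|^{-b}\varphi_1)=\big(b^2-(k-2)b-\mu_1\big)|x|^{-b-2}\varphi_1<0.$$
So $f_2$ has the required properties on $\{d_0\le2\delta_1|x|\}$, for some $\delta_1>0$.

Work in one component of the complement. Let $g$ be homogeneous of degree one and equal to $1$ on the leaf, and let $g_2=|f_2|^{1/(1+b)}$. Near $\bC_0$, with $\sigma=d_0/|x|$, these functions are comparable to $|x|\sigma^{1/(1+\gamma)}$ and $|x|\sigma^{1/(1+b)}$ respectively. As $b>\gamma$, we can choose $\kappa>0$, and then $\delta_2<\delta_1/2$, so that
$$\kappa g_2<g/4\ \text{ for }\delta_1\le\sigma\le2\delta_1,\qquad\kappa g_2>4g\ \text{ for }\sigma\le2\delta_2.$$

The leaf carries the positive Jacobi field $x\cdot\nu$. Hence $(\Delta+|A|^2)u=-1$ can be solved on any smooth compact piece of it. The normal graph of a small positive multiple of $u$ is strictly mean convex. Its dilates define a function $g_1$ on $\{\sigma\ge\delta_2\}$, homogeneous of degree one and close to $g$, with $\mathcal M[g_1]>0$.

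By the computation in Lemma \ref{sub}, for large $\Lambda$ the Hessians of $g_1^\Lambda$ and $g_2^\Lambda$ have positive trace on every hyperplane in the region $\{\delta_2\le\sigma\le2\delta_1\}$. Let $\widetilde{\max}(s,t)$ be smooth, convex, nondecreasing and homogeneous of degree one on $(0,\infty)^2$, and equal to $\max(s,t)$ when $s/t\notin(\frac12,2)$. Then
$$W=\widetilde{\max}\big(g_1^\Lambda,(\kappa g_2)^\Lambda\big)$$
has the same trace property in that region. It extends smoothly by $(\kappa g_2)^\Lambda$ for smaller $\sigma$, and by $g_1^\Lambda$ for larger $\sigma$.

Homogeneity gives $\nabla W\ne0$, and $\mathcal M[W]>0$ throughout the component. Take $f_0=\pm\kappa^{-1-b}W^{(1+b)/\Lambda}$ on the two components. It equals $f_2$ near $\bC_0$, and compactness gives the lower bound elsewhere.
\end{proof}

\begin{defi}\label{edge}
A point $z$ of a hypercone $\bC$ is an \emph{edge point modelled on} $\bC_0$ if there is a homeomorphism $\Psi$ from a neighborhood of $0\in\R^{k+1}\times\R^l$ to a neighborhood of $z=\Psi(0)$ with the following properties. It carries $\bC_0\times\R^l$ to $\bC$, it is $C^3$ where $x\ne0$, and for some orthogonal map $O$,
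$$|D\Psi-O|+|x||D^2\Psi|+|x|^2|D^3\Psi|\to0\qquad\text{as }(x,y)\to0.$$
\end{defi}

For example, an isolated singular point of the link of $\bC$ with multiplicity one tangent cone $\bC_0$ is an edge point. Indeed, by \cite{S2} and elliptic regularity, the link is a graph over $\bC_0$ whose scale invariant $C^3$ norm tends to zero.

\begin{proof}[Proof of Theorem \ref{examples}]
(a) Near an edge point, $\rho\circ\Psi$ is comparable to $|x|$, and $d\circ\Psi$ to $d_0(x)$. Let $f=f_0\circ\Psi^{-1}$, where $f_0$ is regarded as independent of $y$.

The function $\mathcal M[f]\circ\Psi-\mathcal M[f_0]$ has size $o(|x|^{-1})$ and gradient $o(|x|^{-2})$. It vanishes on $\bC_0\times\R^l$, since both hypersurfaces are minimal. Hence it is $o(d_0/|x|^2)$. So Lemma \ref{sub} applies to $w=|f|$ in a small ball, and gives (B2).

Since $w$ is comparable to $d\rho^b$, (B1) holds and $\psi\le C\rho^{-b}$. Finally, $|x|^{-2b-3}$ is locally integrable on $\R^{k+1}$ because $b<\frac{k-2}2$. This is (B3).

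(b) These cones are minimal by Tkachev \cite{Tk}. Let $\Pi$ be the defining cubic and $Q_i=\langle A_ix,x\rangle$. Then
$$|\nabla\Pi|^2=4|\zeta|^2|x|^2+\sum_iQ_i^2.$$
Away from the origin, the critical set of $\Pi$ consists of the two disjoint manifolds $\{x=0\}$ and $\{\zeta=0,\ Q=0\}$. The second is smooth because the vectors $A_ix$ are orthogonal, of length $|x|$.

On the first, the normal Hessian is $2\sum\zeta_iA_i$, with eigenvalues $\pm2|\zeta|$, each of multiplicity $N/2$. On the second, it has eigenvalues $\pm2|x|$, each of multiplicity $j$. By the Morse--Bott lemma, every singular point other than $0$ is an edge point modelled on a Simons cone in $\R^N$ or $\R^{2j}$. Simons cones in dimensions at least $8$ are strictly stable and strictly minimizing \cite{HS,Li}, so (a) applies.

(c) The regular part is minimal by \cite{BCH}. Put $N=q-p\ge3$, so that $n-m=N+1$. The matrices of rank at most $p-2$ have codimension $N+3$ in $\bC$, so $|\bC|$ is stationary.

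Let $\sigma_1\ge\dots\ge\sigma_p$ be the singular values of $X$. Then $d=\sigma_p$. Near a matrix of rank $p-1$ in diagonal form, with invertible block $D$, the cone is given in blocks by
$$X_{22}=X_{21}(D+X_{11})^{-1}X_{12}.$$
Hence $\rho$ is comparable to $\sigma_{p-1}$, and $\rho\le\sqrt2\,\sigma_{p-1}$. We take
$$w=\sqrt{\det XX^T}=\sigma_1\cdots\sigma_p,$$
which satisfies (B1).

To check (B2), we may assume that $X=(\operatorname{diag}\sigma_i\,|\,0)$. Let $a_i=1/\sigma_i$ and $s=\sum_{i<p}a_i^2$. For a perturbation $(Y\,|\,Z)$, the expansion of $\log w$ to second order is
$$\log w+\sum_ia_iY_{ii}-\frac12\sum_{i,k}a_ia_kY_{ik}Y_{ki}+\frac12\sum_{i,k}a_i^2Z_{ik}^2.$$
So the eigenvalues of $D^2\log w+3\,\nabla\log w\otimes\nabla\log w$ are:
\begin{itemize}
\item $\pm a_ia_k$, for $i<k$;
\item $a_i^2$, each with multiplicity $N$;
\item those of the $p\times p$ matrix $\mathcal B=3aa^T-\operatorname{diag}(a_i^2)$.
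\end{itemize}

The matrix $\mathcal B$ has exactly one positive eigenvalue $\lambda_1$. It satisfies $\lambda_1\ge2a_p^2$ and $3\sum_ia_i^2/(\lambda_1+a_i^2)=1$. For $\lambda=2a_p^2+\frac92s$ we have $\lambda+a_p^2\le\frac32\lambda$, and so
$$3\sum_i\frac{a_i^2}{\lambda+a_i^2}\le1-\frac{9s/2}{\lambda+a_p^2}+\frac{3s}\lambda\le1.$$
Therefore $\lambda_1\le2a_p^2+\frac92s$.

The least trace over an $m$-plane is the full trace minus the $N+1$ largest eigenvalues. These are $\lambda_1$ and $N$ copies of $a_p^2$. The least trace is thus
$$Ns+2(a_p^2+s)-\lambda_1\ge\big(N-\tfrac52\big)s\ge\tfrac12\sigma_{p-1}^{-2}.$$
This proves (B2).

For (B3), singular values are $1$-Lipschitz, so $\psi\le C\prod_{i<p}\sigma_i^{-1}$. The density of the singular values under Lebesgue measure is a constant times $\prod_i\sigma_i^N\prod_{i<k}(\sigma_i^2-\sigma_k^2)$. On bounded sets this is at most $C\sigma_{p-1}^{2N}\prod_{i<p}\sigma_i^2$. In these coordinates the integrand in (B3) is at most
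$$C\sigma_{p-1}^{2N}\,\sigma_{p-1}^{-N-3}=C\sigma_{p-1}^{N-3},$$
which is bounded.
\end{proof}

\end{document}
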